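\documentclass[12pt]{article}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[raggedright,small,bf]{titlesec}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\jq}{\langle q\rangle}
\newcommand{\ho}{\hat\omega}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Scattering for systems of wave equations without a null condition and with prescribed dynamics at null infinity}
\author{Claude}
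\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the scattering problem at null infinity for systems of quasilinear wave equations in three space dimensions whose coefficients depend on the derivatives of the unknown. No form of the null condition is assumed, and the waves need not be small. The scattering data are solutions of H\"ormander's asymptotic system. Under a condition on the linearised asymptotic flow, which we call tameness, every slowly growing solution of the asymptotic system is radiated by exactly one slowly growing solution of the wave system, and every tame, slowly growing solution of the wave system arises in this way. Tameness is automatic for scalar equations and triangular systems at any amplitude, which includes irrotational compressible Euler flow and John's equation. It is also automatic for arbitrary systems at small amplitude, even if the dynamics at null infinity is chaotic. An example shows that uniqueness fails without it. The proof matches the wave zone to the interior and exterior of the light cone to arbitrarily high order.
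\end{abstract}

\tableofcontents

\section{Introduction}

A solution of $\Box\phi=0$ on $\R^{3+1}$ with decaying data, where $\Box=-\pa_t^2+\triangle_x$, is described near the light cone by its radiation field,
\begin{equation}\label{eq:rad}
\phi(t,r\omega)\sim\frac{\mathcal F_0(r-t,\omega)}{r}\qquad (r\sim t,\ r\to\infty).
\end{equation}
The function $\mathcal F_0$ can be prescribed, and it determines the solution \cite{F80}. Lindblad and Schlue \cite{LS23} studied what becomes of this picture in the presence of a source $n(r-t,\omega)/r^2$. A logarithm then appears in \eqref{eq:rad}, and the solution approaches homogeneous solutions away from the cone. They constructed solutions from infinity by matching the expansions in these regions.

Such sources are models for quadratic nonlinearities that violate the null condition. In this paper we treat the nonlinear problem itself, for a general system
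\begin{equation}\label{eq:sys}
P(u):=\Box u+h^{\alpha\beta}(\pa u)\,\pa_\alpha\pa_\beta u-F(\pa u)=0,\qquad u:\R^{3+1}\to\R^n .
\end{equation}
The real functions $h^{\alpha\beta}=h^{\beta\alpha}$ and the map $F$ are smooth, with $h(0)=0$, $F(0)=0$ and $F'(0)=0$. We assume nothing else about them.

Put $q=r-t$, $s=\ln t$ and $\ho=(-1,\omega)$. If we insert $\pa_\alpha u\sim r^{-1}\ho_\alpha V(s,q,\omega)$ in \eqref{eq:sys}, the terms of order $r^{-2}$ give H\"ormander's \emph{asymptotic system} \cite{H87,H97}
\begin{equation}\label{eq:asym}
\A(V):=2\pa_sV+G(V)\,\pa_qV-Q(V)=0 .
\end{equation}
The linear form $G$ and the quadratic map $Q$ depend on $\omega$, and are given by
\[
G(V)=\ho_\alpha\ho_\beta\,(h^{\alpha\beta})'(0)[\ho\otimes V],\qquad Q(V)=\tfrac12F''(0)[\ho\otimes V,\ho\otimes V].
\]
The null condition says that $G=0$ and $Q=0$, and then $V=\pa_q\mathcal F_0$ does not depend on $s$. In general $V$ has no limit as $s\to\infty$. It may grow, rotate, spread out as a rarefaction wave, or move chaotically.

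\subsection{Scattering problems for systems without a null condition.}

When there is no radiation field, the natural candidate for the scattering data is the whole solution $V$. This leads to the following problem.

\begin{quote}
\textsl{Given a solution $V$ of \eqref{eq:asym} for large $s$, find a solution $u$ of \eqref{eq:sys} with $\pa u\sim r^{-1}\ho V$. Show that it is unique, and that all solutions of \eqref{eq:sys} with comparable decay are obtained in this way.}
\end{quote}

\subsubsection{Profiles and fields.}

We fix $0<\gamma<1$ and set $\tau=t+\jq$, which on spacetime is comparable to $t+r$. All functions are considered for large $t$, and we identify two functions that agree for large $t$. On spacetime, $Z$ denotes a translation, a rotation $\Omega$, a boost or the scaling field. On functions of $(s,q,\omega)\in\R\times\R\times\Sp$ we use the fields $\Gamma\in\{\pa_s,\jq\pa_q,\Omega\}$. For a positive weight $\varphi$ we write
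\[
f=O_{\ell,\delta}(\varphi)\quad\text{if}\quad |Z^If|\le C\tau^{\delta}\varphi\quad\text{for }|I|\le\ell,\ t\ge T,
\]
with some $C$ and $T$. For functions of $(s,q,\omega)$, $Z$ is replaced by $\Gamma$. We always take $\delta<\gamma/2$.

The components of $u$ that do not enter $F$ are allowed to decay more slowly than the others. Let $E\subset\R^n$ be the space of vectors $e$ with $F(p+\xi\otimes e)=F(p)$ for all $p$ and $\xi$. A \emph{tail} is a smooth function $N:\Sp\to E$, possibly zero. Fix a smooth $\theta$ with $\theta(q)=0$ for $q\le-1$ and $\theta(q)=1$ for $q\ge1$, and set
\begin{equation}\label{eq:tail}
V_N=\theta(q)N(\omega),\qquad u_N(t,x)=\frac1{2\pi}\int_{\Sp}\theta(x\cdot\sigma-t)N(\sigma)\,\ud S(\sigma).
\end{equation}
Then $u_N$ is a free wave. Outside the light cone, $\pa u_N$ is asymptotic to a homogeneous solution of degree $-1$, of the kind classified in \cite{LS23}.

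We say that $V$ is a \emph{profile}, and that $u$ is a \emph{field}, \emph{of class $(\ell,\delta)$} if for some tail $N$
\begin{equation}\label{eq:class}
V-V_N=O_{\ell,\delta}(\jq^{-\gamma}),\qquad\text{respectively}\qquad \pa(u-u_N)=O_{\ell,\delta}(\tau^{-1}\jq^{-\gamma}).
\end{equation}
The tail is determined by $V$, and by $u$ (see Lemma~\ref{lem:tail}). If $\|\pa Z^Iu(t)\|_{L^2}\les t^\delta$ for $|I|\le\ell+2$, then the Klainerman--Sobolev inequality shows that $u$ is of class $(\ell,\delta)$ with $\gamma=1/2$ and $N=0$. So \eqref{eq:class} covers the usual conclusion of a global existence theorem.

Let $\chi=\chi(q/t)$ be a smooth cutoff, equal to $1$ for $|q|\le t/4$ and supported in the wave zone $\W=\{|q|\le t/2\}$. The profile of a field $u$ is
\[
V[u]=V_N+\chi\,r\pa_r(u-u_N).
\]
We say that $u$ \emph{radiates} $V$ if $|V[u]-V|\les t^{-\gamma/2}$, uniformly in $q$ and $\omega$.

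\subsubsection{Tame profiles.}

The linearisation of \eqref{eq:asym} at $V$ is
\[
\A'[V]Y=2\pa_sY+G(V)\pa_qY-\M[V]Y,\qquad \M[V]Y=Q'(V)Y-G(Y)\pa_qV .
\]
Its characteristics are the curves $2\dot q=G(V)$ with $\omega$ fixed, where the dot denotes $\ud/\ud s$. We call a profile \emph{$(K,\delta)$-tame} if there is a matrix $D=\operatorname{diag}(e^{-\kappa_1s},\dots,e^{-\kappa_ns})$, with $0\le\kappa_i\le\delta$, such that the following hold for large $s$.
\begin{itemize}
\item[(T1)] $G(V)$ is bounded, and $|G(\pa_qV)|+|D\M[V]D^{-1}|\le K$.
\item[(T2)] There is a constant $C$ such that, along every characteristic, all solutions of the linear equations $2\dot y=\M[V]y$ and $2\dot z=-G(\pa_qV)z$ satisfy
\[
|Dy|(s)\le Ce^{\delta(s'-s)}|Dy|(s'),\qquad |z|(s)\le Ce^{\delta(s'-s)}|z|(s')\qquad(s\le s').
\]
\end{itemize}
A field $u$ is $(K,\delta)$-tame if $V[u]$ is. The number $K$ measures the amplitude and may be large. Condition (T2) says that perturbations of $V$ do not contract, and characteristics do not separate, at an exponential rate above $\delta$. The matrix $D$ allows some components to grow, as they do under the weak null condition.

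\subsubsection{Scattering results for arbitrary systems.}

\begin{theorem}[Scattering without a null condition]\label{thm:main}
Consider any system \eqref{eq:sys}. Let $0<\gamma<1$, $K\ge1$, $k\in\mathbb N$ and $0<\eps<\gamma/2$. Then there are $\ell\ge k$ and $0<\delta\le\eps$ with the following properties.
\begin{itemize}
\item[(i)] \emph{Existence.} Every $(K,\delta)$-tame solution $V$ of \eqref{eq:asym} of class $(\ell,\delta)$ is radiated by a solution $u$ of \eqref{eq:sys} on a half-space $t\ge T$, which is of class $(k,\eps)$ and $(K+1,\eps)$-tame.
\item[(ii)] \emph{Completeness.} Every $(K,\delta)$-tame solution $u$ of \eqref{eq:sys} of class $(\ell,\delta)$ radiates a solution $V$ of \eqref{eq:asym}, which is of class $(k,\eps)$ and $(K+1,\eps)$-tame.
\item[(iii)] \emph{Uniqueness.} Let $V$ be a $(K,\delta)$-tame profile of class $(\ell,\delta)$. Up to an additive constant, at most one solution of \eqref{eq:sys} of class $(\ell,\delta)$ radiates $V$. At most one solution $V'$ of \eqref{eq:asym} of class $(\ell,\delta)$ satisfies $|V'-V|\les t^{-\gamma/2}$.
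\end{itemize}
In (i) and (ii) we have, on the whole half-space,
\begin{equation}\label{eq:precise}
\pa_\alpha u=\pa_\alpha u_N+\chi\,\frac{\ho_\alpha}{r}\,(V-V_N)+O_{k,\eps}(\tau^{-1-\gamma}).
\end{equation}
\end{theorem}

Statement (iii) does not involve $k$ and $\eps$. Let $(\ell_0,\delta_0)$ be a pair for which it holds with $K+1$ in place of $K$. For $k\ge\ell_0$ and $\eps\le\delta_0$, the solutions in (i) and (ii) are then unique.

The loss of derivatives disappears in the smooth category. We call a profile or a field \emph{regular} if it is of class $(\ell,\delta)$ for all $\ell$ and all $\delta>0$. We call it \emph{tame} if, for some $K$, it is $(K,\delta)$-tame for all $\delta>0$.

\begin{cor}[The scattering correspondence]\label{cor:bij}
For every system \eqref{eq:sys}, the relation ``$u$ radiates $V$'' is a bijection between the tame regular solutions of \eqref{eq:sys}, modulo constants, and the tame regular solutions of \eqref{eq:asym}.
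\end{cor}

The solution in Theorem~\ref{thm:main}(i) has the form $u=u_{asym}+u_{rem}$. The energy estimate for the remainder loses a power of $t$ that grows with $K$, so $u_{asym}$ has to solve the equation to high order. We achieve this by alternating two corrections:
\begin{equation}\label{eq:scheme}
\tau^{-2-\nu}\quad\xrightarrow{\ \ \Box^{-1}\ \ }\quad\tau^{-2-\nu}\jq^{-\gamma}\quad\xrightarrow{\ \ \A'[V]^{-1}\ \ }\quad\tau^{-2-\nu-\gamma}.
\end{equation}
An error of size $\tau^{-2-\nu}$ is first convolved with the backward fundamental solution of $\Box$. The coefficients of the linearised equation decay in $q$, so the new error is concentrated near the cone. It is then removed by solving the linearised asymptotic system backwards from $s=\infty$, which is where (T2) is used. Each round gains $\tau^{-\gamma}$, whatever the size of $V$. The same two steps show that two solutions with the same profile agree to high order.

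\begin{remark}
In \cite{LS23} the expansions are matched to second order by explicit formulas. Scheme \eqref{eq:scheme} carries out the matching to any order, without computing the homogeneous solutions. There is no compatibility condition on $V$. The conditions in \cite{LS23} express that certain lower order terms vanish in the exterior, and we leave these terms free.
\end{remark}

\subsection{Equations for which tameness is automatic.}

\subsubsection{Scalar equations and triangular systems.}

\begin{theorem}[Classification at any amplitude]\label{thm:scalar}
Suppose that $n=1$, or that $G=0$ and each component $Q^i$ depends only on $V^1,\dots,V^{i-1}$. Then all regular solutions of \eqref{eq:sys} and of \eqref{eq:asym} are tame. Hence the regular solutions of \eqref{eq:sys}, modulo constants, are in bijection with the regular solutions of \eqref{eq:asym}.
\end{theorem}

The second case contains all systems with the null condition, and the model $\Box\psi=0$, $\Box\phi=(\pa_t\psi)^2$ that motivates \cite{LS23}. The first case contains equations that violate even the weak null condition of \cite{LR03}. In the following examples, a \emph{symbol} is a smooth $V_0(q,\omega)$ such that $|\pa_q^j\Omega^I(V_0-V_N)|\les\jq^{-\gamma-j}$ for some tail $N$ and all $j,I$. The details are in Section~\ref{sec:examples}.

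For John's equation $\Box u=(\pa_tu)^2$, all nontrivial solutions with compactly supported data blow up \cite{J81}. The asymptotic equation is $2\pa_sV=V^2$. Every regular solution radiates a profile $V\le0$. Every symbol $V_0\le0$ generates a profile that is radiated by a unique regular solution.

For an irrotational isentropic flow of a polytropic gas near a constant state, the asymptotic equation is Burgers' equation. Every regular flow radiates a rarefaction wave, $\pa_qV\ge0$. Every symbol with $\pa_qV_0\ge0$, of any size and without symmetry, generates a rarefaction wave that is radiated by a unique regular flow.

\subsubsection{Arbitrary systems at small amplitude.}

For small waves, the class and the tameness follow from a pointwise bound. In the next theorem, the bounds in square brackets are required only if $h\not\equiv0$.

\begin{theorem}[Scattering at small amplitude]\label{thm:small}
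For every system \eqref{eq:sys} and every $\gamma$ there are $\ell$ and $\eta,\eta_0>0$ with the following properties.
\begin{itemize}
\item[(i)] Let $V$ be a smooth solution of \eqref{eq:asym} for $s\ge0$ such that $V|_{s=0}$ is a symbol, $|V|\le\eta$ \textup[and $|\pa_qV|\le\eta$\textup]. Then $V$ is radiated by a solution of \eqref{eq:sys}. This solution is unique up to a constant in the class $(\ell_0,\delta_0)$ that belongs to $K=1$.
\item[(ii)] Let $\gamma=1/2$. Let $u$ be a smooth solution of \eqref{eq:sys} for $t\ge0$ with
\[
\sum_{|I|\le\ell}\|\pa Z^Iu(0)\|_{L^2}\le\eta_0,\qquad(1+t)|\pa u|\le\eta\qquad\big[\text{and }(1+t)|\pa^2u|\le\eta\big].
\]
Then $u$ radiates a solution $V$ of \eqref{eq:asym}. Among the solutions with these bounds, $V$ determines $u$ up to a constant.
\end{itemize}
\end{theorem}

No restriction is placed on the dynamics of \eqref{eq:asym}. For example, every bounded forward orbit of a quadratic vector field, such as the Lorenz field, is traced along a light ray by a solution of a semilinear wave system; see Section~\ref{sec:examples}.

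\subsubsection{Failure of uniqueness without tameness.}

At large amplitude, condition (T2) cannot be dropped, even if the profiles are required to agree at a fast polynomial rate.

\begin{theorem}[Non-uniqueness]\label{thm:non}
Consider the system $\Box u^1=0$, $\Box u^2=\pa_tu^1\,\pa_tu^2$, and let $a\ge1$. There is a regular solution $V$ of \eqref{eq:asym}, independent of $s$ and satisfying \textup{(T1)}, with the following property. For all $k$, $\eps$ and $Y_0\in C_c^\infty((-1,1)\times\Sp)$ there is a solution $u$ of class $(k,\eps)$ that radiates $V$, such that $u^1$ does not depend on $Y_0$ and the second component of $V[u]$ is $t^{-a}Y_0+o(t^{-a})$.
\end{theorem}

\subsection{Comments on related work.}

\subsubsection{Scattering from infinity.}

Lindblad and Schlue \cite{LS20} constructed solutions with small prescribed radiation fields for semilinear equations with the null condition, and for semilinear models of Einstein's equations. Yu proved existence of wave operators and asymptotic completeness for small solutions of the scalar equation $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0$ \cite{Y20,Y21a}; see also \cite{DP20}. He also proved a uniqueness theorem under the null condition \cite{Y21b}.

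The result closest to Theorem~\ref{thm:main} is that of Yu \cite{Y22}. For a general quasilinear system he constructs a solution from each admissible solution of a Lagrangian form of the asymptotic system, and he applies this to John's equations and to irrotational Euler flow. His amplitude is small, and his profile has to decay faster than $|q|^{-2}$ in the interior. He notes that this rate appears too strong for the forward problem. Theorem~\ref{thm:main} removes the smallness and allows any rate $|q|^{-\gamma}$, and it adds uniqueness and the converse. We know of no earlier uniqueness or completeness theorem for general systems. On the other hand, \cite{Y22} allows the coefficients to depend on $u$ itself, and we do not. In particular, our results do not cover Einstein's equations in wave coordinates.

\subsubsection{The forward problem.}

We do not decide which Cauchy data lead to global solutions. For small data this has been studied under structural conditions by Katayama, Matoba and Sunagawa \cite{KMS15} and by Keir \cite{Ke18,Ke19}. Asymptotics for semilinear systems of this kind are obtained in \cite{Ka12,KMS15}. Keir \cite{Ke19} raised the question of a scattering theory for systems whose asymptotic flow is bounded but does not converge, such as the rigid body equations. Theorem~\ref{thm:small} gives such a theory for the solutions with sharp decay. For compressible Euler flow, Abbrescia, Speck and Yu \cite{ASY26} constructed global spherically symmetric solutions with a rarefactive $1/r$ tail. Klainerman, Wang, Yang and Yu \cite{KWYY26} showed that small compactly supported irrotational perturbations form shocks.

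\subsubsection{Methods.}

Improving an approximate solution at one boundary face after another is a standard idea of geometric analysis; for wave equations see \cite{HV20,Kad24,KK25}. Overcoming a large growth rate in a backward energy estimate by a rapidly decaying error is an idea used in \cite{DHR}. We also use the radial estimates of \cite{LS23}, the ghost weight of Alinhac \cite{A01}, and an ordering of vector fields in the manner of Lindblad \cite{L08}. Lemma~\ref{lem:rough} is a form of the classical stability of Bohl exponents. The new point is that the two steps \eqref{eq:scheme} gain a fixed power for every system, with no information on the asymptotic flow beyond (T1) and (T2).

\subsection{Structure of the paper.}

In Section~\ref{sec:exp} we compare the wave system with the asymptotic system. In Section~\ref{sec:null} we solve the asymptotic system from infinity and prove completeness. Section~\ref{sec:match} contains the matching. In Section~\ref{sec:rem} we estimate the remainder and finish the proof of Theorem~\ref{thm:main}. Section~\ref{sec:large} treats the applications at large amplitude, and Section~\ref{sec:small} those at small amplitude. The appendix contains two facts about the flat wave equation.

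\section{Expansion of the wave system close to the light cone}\label{sec:exp}

In this section we show that $P$ and its linearisation agree with $r^{-2}\A$ and $r^{-2}\A'$, up to terms that are smaller by a factor $\tau^{-\gamma}$.

\subsection{Conventions.}

In Sections~\ref{sec:exp}--\ref{sec:rem} the system and the numbers $\gamma,K,k,\eps$ are fixed, and the given fields and profiles are of class $(\ell,\delta)$. We abbreviate $O_{\ell',c\delta}$ to $O$. The numbers $\ell'$ and $c$ may change from line to line. They depend only on $\ell$ and the fixed quantities, and $\ell'\to\infty$ as $\ell\to\infty$. The fields and profiles that we construct are of class $(\ell',c\delta)$.

Each proof has a number of steps that is bounded in terms of the fixed quantities. We first choose $\ell$ so large that $\ell'$ always exceeds the number of derivatives used. We then choose $\delta$ so small that always $c\delta\le\min(\eps,\gamma/100)$. Constants $C$ and the time $T$ may depend on the given functions.

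We use the standard properties of the fields $Z$ \cite{K85,H97}. The commutator $[Z,\pa]$ is a constant combination of translations, and $[\Box,Z]$ is $0$ or $2\Box$. Moreover $\jq|\pa f|\les\sum|Zf|$, so that
\begin{equation}\label{eq:gain}
f=O(\varphi)\quad\Longrightarrow\quad\pa f=O(\jq^{-1}\varphi).
\end{equation}
In the coordinates $(s,q,\omega)$ we have $\pa_q=\pa_r$ and $\pa_s=t(\pa_t+\pa_r)$. The scaling field is $\pa_s+q\pa_q$, and the radial boost is $(r/t)\pa_s-q\pa_q$. Hence in $\W$ the $Z$'s are combinations of the $\Gamma$'s with coefficients that are bounded with all derivatives, and conversely. So the two meanings of $O$ agree in $\W$, and
\begin{equation}\label{eq:good}
f=O(\varphi)\quad\Longrightarrow\quad\pa_\alpha f=\ho_\alpha\pa_rf+O(\tau^{-1}\varphi)\quad\text{in }\W .
\end{equation}

\subsection{From waves to profiles and back.}

For a function $w$ on spacetime and a function $Y$ of $(s,q,\omega)$ we set
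\[
Y[w]=\chi\,r\pa_rw,\qquad\I[Y]=\frac{\chi}{r}\int_0^qY(s,q',\omega)\,\ud q' .
\]

\begin{lemma}\label{lem:basic}
(a) If $\pa w=O(\tau^{-1}\jq^{-\gamma})$, then $w=O(\tau^{-\gamma})$ after a constant is subtracted.

(b) If $w=O(\tau^{-\mu})$ and $Y=Y[w]$, then on the whole half-space
\begin{align}
\pa_\alpha w&=r^{-1}\ho_\alpha Y+O(\tau^{-1-\mu}),\label{eq:d1}\\
\pa_\alpha\pa_\beta w&=r^{-1}\ho_\alpha\ho_\beta\,\pa_qY+O(\tau^{-1-\mu}\jq^{-1}),\label{eq:d2}\\
\Box w&=2r^{-2}\pa_sY+O(\tau^{-2-\mu}).\label{eq:d3}
\end{align}

(c) If $Y=O(\tau^{-\nu}\jq^{-\gamma})$ and $w=\I[Y]$, then
\[
w=O(\tau^{-\nu-\gamma}),\qquad\pa w=O(\tau^{-1-\nu}\jq^{-\gamma}),\qquad Y[w]=Y+O(\tau^{-\nu-\gamma}).
\]
\end{lemma}

\begin{proof}
(a) For $r\ge2t$ we have $|\pa w|\les r^{-1-\gamma+c\delta}$. So $w$ has a limit as $r\to\infty$, which is independent of $t$ and $\omega$, and we subtract it. Also $Z^Iw\to0$ as $r\to\infty$ for $|I|\ge1$, because $|Zf|\les\tau|\pa f|$. Now integrate $\pa_rZ^Iw$ from $r=\infty$. Since $\gamma<1$,
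\[
\int_r^\infty(t+\rho)^{-1+c\delta}\langle\rho-t\rangle^{-\gamma}\,\ud\rho\les\tau^{-\gamma+c\delta}.
\]

(b) By \eqref{eq:gain}, $Y=O(\tau^{1-\mu}\jq^{-1})$. Where $|q|\ge t/4$ we have $\jq\sim\tau$, and every term is of the size of the error. Where $\chi=1$, \eqref{eq:d1} is \eqref{eq:good}, and \eqref{eq:d2} follows by differentiating it. With $L=\pa_t+\pa_r=t^{-1}\pa_s$ we have
\[
r\Box w=2L(r\pa_rw)+2Lw-L^2(rw)+r^{-1}\triangle_\omega w=2t^{-1}\pa_sY+O(\tau^{-1-\mu}).
\]
Since $t^{-1}-r^{-1}=O(\jq\tau^{-2})$ in $\W$, this gives \eqref{eq:d3}.

(c) In $\W$ we have $\tau\sim t$, so $w=O(\tau^{-1-\nu}\jq^{1-\gamma})$. This gives the first two bounds. Where $\chi=1$ we have $Y[w]=Y-w$. Elsewhere $Y$ and $Y[w]$ are both $O(\tau^{-\nu-\gamma})$.
\end{proof}

\subsection{The wave system and its linearisation.}

Let $u$ be a field with tail $N$, and put $\bar u=u-u_N$. We normalise $\bar u=O(\tau^{-\gamma})$ by Lemma~\ref{lem:basic}(a). The linearisation of $P$ at $u$ is
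\[
P'[u]w=\Box w+h^{\alpha\beta}\pa_\alpha\pa_\beta w+B^\alpha\pa_\alpha w,
\]
where $h=h(\pa u)$ and
\[
B^\alpha\pa_\alpha w=(h^{\beta\lambda})'(\pa u)[\pa w]\,\pa_\beta\pa_\lambda u-F'(\pa\bar u)[\pa w].
\]
Here we used that $N$ takes values in $E$. For the same reason $F(\pa u)=F(\pa\bar u)$ and $Q(V)=Q(V-V_N)$.

\begin{lemma}\label{lem:comp}
Let $u$ be a field and $V=V[u]$.

(a) We have $h=O(\tau^{-1})$ and $B=O(\tau^{-1}\jq^{-\gamma})$. In $\W$,
\begin{align*}
\ho_\alpha\ho_\beta\,h^{\alpha\beta}&=r^{-1}G(V)+O(\tau^{-1-\gamma}\jq^{\gamma}),\\
\ho_\alpha\ho_\beta\,\pa_rh^{\alpha\beta}&=r^{-1}G(\pa_qV)+O(\tau^{-1-\gamma}),\\
\ho_\alpha B^\alpha&=-r^{-1}\M[V]+O(\tau^{-1-\gamma}).
\end{align*}

(b) The function $\A(V)$ is supported in $\W$, and $P(u)=r^{-2}\A(V)+O(\tau^{-2-\gamma})$.

(c) If $w=O(\tau^{-\mu})$ and $Y[w]=O(\tau^{-\nu})$ with $\mu\le\nu+\gamma$, then
\[
P'[u]w=r^{-2}\A'[V]\,Y[w]+O(\tau^{-2-\mu}).
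\]

(d) If $\pa w=O(\tau^{-1-\nu})$ with $\nu\ge0$, then
\[
P'[u]w-\Box w=O(\tau^{-2-\nu}\jq^{-\gamma}),\qquad P(u+w)-P(u)-P'[u]w=O(\tau^{-2-2\nu}).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:tail} and \eqref{eq:gain} give $\pa u=O(\tau^{-1})$ and $\pa^2u=O(\tau^{-1}\jq^{-1})$. We combine Lemma~\ref{lem:tail} with Lemma~\ref{lem:basic}(b) for $\bar u$, and use $\jq\tau^{-2}\le\tau^{-1-\gamma}\jq^\gamma$. The result is
\begin{align*}
\pa_\alpha\bar u&=r^{-1}\ho_\alpha(V-V_N)+O(\tau^{-1-\gamma}),&\Box u&=2r^{-2}\pa_sV+O(\tau^{-2-\gamma}),\\
\pa_\alpha u&=r^{-1}\ho_\alpha V+O(\tau^{-1-\gamma}\jq^\gamma),&\pa_\alpha\pa_\beta u&=r^{-1}\ho_\alpha\ho_\beta\,\pa_qV+O(\tau^{-1-\gamma}\jq^{\gamma-1}).
\end{align*}
Statement (a) follows by Taylor expansion of $h$, $h'$ and $F'$ at the origin. The Taylor remainders are $O(\tau^{-2})$.

Outside $\W$, $V$ is $0$ or $N(\omega)$, so $\A(V)=0$ there, and each term of $P(u)$ is $O(\tau^{-2-\gamma})$. In $\W$ the formulas above give
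\[
h^{\alpha\beta}\pa_\alpha\pa_\beta u=r^{-2}G(V)\pa_qV+O(\tau^{-2-\gamma}\jq^{\gamma-1}),\qquad F(\pa\bar u)=r^{-2}Q(V)+O(\tau^{-2-\gamma}).
\]
This proves (b).

For (c), insert \eqref{eq:d1}--\eqref{eq:d3} in $P'[u]w$. The errors in these formulas contribute $O(\tau^{-2-\mu})$. In the main terms we use (a). Since $\pa_qY[w]=O(\tau^{-\nu}\jq^{-1})$, the errors in (a) contribute $O(\tau^{-2-\nu-\gamma})$.

Statement (d) follows from the bounds for $h$ and $B$, from $\pa^2w=O(\tau^{-1-\nu}\jq^{-1})$, and from Taylor's formula.
\end{proof}

\section{Solving the asymptotic system from infinity}\label{sec:null}

In this section we show that a tame approximate solution of \eqref{eq:asym} is asymptotic to exactly one true solution.

\subsection{Stability of tameness.}

Conditions (T1) and (T2) make sense for any scalar function $b$ and matrix function $\M$, with $b$, $\pa_qb$, $\M$ in place of $G(V)$, $G(\pa_qV)$, $\M[V]$.

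\begin{lemma}\label{lem:rough}
Let $V$ be a $(K,\delta)$-tame profile, and suppose that
\begin{equation}\label{eq:close}
|b-G(V)|+|\pa_qb-G(\pa_qV)|+|\M-\M[V]|\le C_0\,t^{-\gamma/8}.
\end{equation}
Then $(b,\M)$ satisfies \textup{(T1)} and \textup{(T2)} with $(K+1,2\delta)$ and the same $D$, for $t\ge T$. The time $T$ and the constant in \textup{(T2)} depend only on $V$, $\delta$ and $C_0$. In particular, a profile $V'$ with $V'-V=O(\tau^{-\gamma/4})$ is $(K+1,2\delta)$-tame.
\end{lemma}

\begin{proof}
Conjugation by $D$ costs at most a factor $t^\delta$, so (T1) is clear. Let $C$ be the constant in (T2) for $V$, and fix $S$ with $Ce^{\delta S}\le\frac12e^{2\delta S}$. On an interval $[s,s+S]$, compare a characteristic of $b$ with the characteristic of $G(V)$ that starts at the same point. Since $|G(\pa_qV)|\le K$, Gronwall's inequality bounds their distance by a multiple of $t^{-\gamma/8}$.

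The $q$-derivatives of $G(\pa_qV)$ and of $D\M[V]D^{-1}$ are bounded by a multiple of $t^{c\delta}$. So the coefficients of the equations for $(Dy,z)$ along the two curves differ by $o(1)$ as $s\to\infty$, uniformly. These coefficients are bounded, so the two propagators over $[s,s+S]$ also differ by $o(1)$. For large $s$, the backward propagator of $(b,\M)$ over such an interval therefore has norm at most $e^{2\delta S}$. Dividing $[s,s']$ into intervals of length $S$ and one shorter interval gives (T2).
\end{proof}

\subsection{The linearised asymptotic system.}

\begin{lemma}\label{lem:transport}
Let $(b,\M)$ be as in Lemma~\ref{lem:rough}, and suppose that $b,\M=O_{j,\delta}(1)$, where $0\le j\le\ell$. Let $\nu\ge\gamma/8$ and $0\le\beta\le1$, and suppose that $|\Gamma^If|\le\tau^{-\nu}\jq^{-\beta}$ for $|I|\le j$ and $t\ge T$. Then the equation
\begin{equation}\label{eq:transport}
2\pa_sY+b\,\pa_qY-\M Y=f
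\end{equation}
has a solution for $t\ge T$ with
\[
|\Gamma^IY|\le C\tau^{-\nu+c\delta}\jq^{-\beta}\qquad(|I|\le j).
\]
It is the only solution with $|Y|\les t^{-\gamma/16}$. The constant $C$ depends on $b$ and $\M$ only through the constants in the hypotheses, and is independent of $T$ for $T$ large.
\end{lemma}

\begin{proof}
We first assume that $f$ vanishes for large $s$, and take the solution that does the same. Let $X^J$ be a product of the fields $\pa_s$ and $\Omega$, and put $Y_{i,J}=\pa_q^iX^JY$ for $i+|J|\le j$. Then
\begin{equation}\label{eq:comm}
(2\pa_s+b\,\pa_q)Y_{i,J}-(\M-i\,\pa_qb)Y_{i,J}=\pa_q^iX^Jf+R_{i,J}.
\end{equation}
Here $R_{i,J}$ is a linear combination of terms
\[
(\pa_q^{i_1}X^{J_1}b)\,Y_{i_2+1,J_2}\quad\text{with }i_1+2|J_1|\ge2,\qquad(\pa_q^{i_1}X^{J_1}\M)\,Y_{i_2,J_2}\quad\text{with }i_1+|J_1|\ge1,
\]
where $i_1+i_2=i$ and $|J_1|+|J_2|=|J|$. In each of them the factor $Y_{i',J'}$ has $i'+|J'|\le j$ and $i'+2|J'|<i+2|J|$. We prove
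\begin{equation}\label{eq:ind}
|Y_{i,J}|\le C\tau^{-\nu+c\delta}\jq^{-\beta-i}
\end{equation}
by induction on $i+2|J|$. By the induction hypothesis, the right side of \eqref{eq:comm} satisfies a bound of this form.

Along a characteristic, the solutions of the homogeneous equation \eqref{eq:comm} are $z^iy$, with $y$ and $z$ as in (T2). By Lemma~\ref{lem:rough}, the propagator from $s'$ back to $s\le s'$ has norm at most $Ce^{(2i+3)\delta s'}$. Since $b$ is bounded, the characteristic through $(s,q)$ passes through a point $(s',q')$ with $|q'-q|\le Cs'$. Hence
\[
\langle q'\rangle^{-1}\le C(1+s')\jq^{-1},\qquad e^{s'}+\langle q'\rangle\ge\tfrac12(e^{s'}+\jq).
\]
Duhamel's formula now gives
\[
|Y_{i,J}(s,q,\omega)|\le C\jq^{-\beta-i}\int_s^\infty e^{c\delta s'}(e^{s'}+\jq)^{-\nu+c\delta}\,\ud s'\le C\tau^{-\nu+(2c+1)\delta}\jq^{-\beta-i}.
\]
This proves \eqref{eq:ind}.

For general $f$, multiply it by a cutoff in $s-S$ and let $S\to\infty$. The same estimate, with $\nu$ slightly decreased, shows that the solutions converge locally uniformly with their derivatives. Finally, a solution of the homogeneous equation with $|Y|\les t^{-\gamma/16}$ satisfies $|Y(s)|\les e^{3\delta s'-\gamma s'/16}$ for all $s'\ge s$, so it vanishes.
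\end{proof}

\subsection{The profile of a solution of the wave system.}

\begin{prop}\label{prop:shadow}
Let $\widetilde V$ be a $(K,\delta)$-tame profile of class $(\ell,\delta)$ with $\A(\widetilde V)=O(\tau^{-\gamma})$. Then there is a solution $V$ of \eqref{eq:asym} with $V-\widetilde V=O(\tau^{-\gamma})$.
\end{prop}

\begin{proof}
The profile $\widetilde V+Y$ solves \eqref{eq:asym} if and only if
\[
2\pa_sY+G(\widetilde V+Y)\pa_qY-\M[\widetilde V]Y=Q(Y)-\A(\widetilde V).
\]
Starting from $Y_0=0$, we define $Y_{i+1}$ by Lemma~\ref{lem:transport} with
\[
b=G(\widetilde V+Y_i),\qquad\M=\M[\widetilde V],\qquad f=Q(Y_i)-\A(\widetilde V).
\]
Suppose that $|\Gamma^IY_i|\le\tau^{-\gamma/2}$ for $|I|\le\ell'$ and $t\ge T$. Then the hypotheses of the lemma hold with constants independent of $i$ and $T$, and $f=O(\tau^{-\gamma})$. Hence
\begin{equation}\label{eq:iter}
|\Gamma^IY_{i+1}|\le C\tau^{-\gamma+c\delta}\le\tau^{-\gamma/2}\qquad(|I|\le\ell'),
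\end{equation}
if $T$ is large. So \eqref{eq:iter} holds for all $i$.

The difference $Y_{i+1}-Y_i$ solves \eqref{eq:transport} with
\[
f=Q(Y_i)-Q(Y_{i-1})-G(Y_i-Y_{i-1})\pa_qY_i,\qquad|f|\le C\tau^{-\gamma/2}|Y_i-Y_{i-1}|.
\]
By the lemma with $j=0$,
\[
\sup\tau^{\gamma/2}|Y_{i+1}-Y_i|\le CT^{-\gamma/4}\sup\tau^{\gamma/2}|Y_i-Y_{i-1}|.
\]
For large $T$ the sequence converges. By \eqref{eq:iter} it converges locally with $\ell'-1$ derivatives, and the limit has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Since $P(u)=0$, Lemma~\ref{lem:comp}(b) gives $\A(V[u])=O(\tau^{-\gamma})$. Proposition~\ref{prop:shadow} gives a solution $V=V[u]+O(\tau^{-\gamma})$, which is $(K+1,2\delta)$-tame by Lemma~\ref{lem:rough}. Formula \eqref{eq:precise} follows from \eqref{eq:d1} for $\bar u$.
\end{proof}

\subsection{Uniqueness of the profile.}

We will use the following interpolation. If $V$ and $V'$ are profiles, then
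\begin{equation}\label{eq:interp}
|V'-V|\les t^{-\gamma/2}\quad\Longrightarrow\quad V'-V=O(\tau^{-\gamma/4}).
\end{equation}
Indeed, letting $q\to\infty$ and then $t\to\infty$ shows that the tails agree. So $V'-V=O(\jq^{-\gamma})$, and therefore $|V'-V|\les\tau^{-\gamma/2}$. On a unit cube in the coordinates $(s,\operatorname{arsinh}q,\omega)$, the weight $\tau$ is comparable to a constant, and the $\Gamma$'s span the coordinate derivatives. Interpolating between $C^0$ and $C^{\ell'}$ on each cube gives \eqref{eq:interp} with $\ell'/2$ derivatives.

\begin{proof}[Proof of the second statement of Theorem~\ref{thm:main}(iii)]
Let $V'$ and $V''$ be two such solutions. Their difference $Y=V''-V'$ solves \eqref{eq:transport} with $f=0$, $b=G(V')$ and
\[
\M Y=Q'\big(\tfrac12(V'+V'')\big)Y-G(Y)\pa_qV''.
\]
By \eqref{eq:interp} these coefficients satisfy \eqref{eq:close}. So $Y=0$ by Lemma~\ref{lem:transport}.
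\end{proof}

\section{Matching of the wave zone to the interior and the exterior to high order}\label{sec:match}

We now carry out the scheme \eqref{eq:scheme}. We write $\Box^{-1}$ for convolution with the backward fundamental solution. By Lemma~\ref{lem:radial}, for $\nu\ge\gamma/4$ and $0\le\beta\le1$,
\begin{equation}\label{eq:boxinv}
f=O(\tau^{-2-\nu}\jq^{-\beta})\quad\Longrightarrow\quad\Box^{-1}f=O(\tau^{-\nu-\beta}),\qquad\pa\,\Box^{-1}f=O(\tau^{-1-\nu}).
\end{equation}

\subsection{The asymptotic solution.}

\begin{lemma}\label{lem:step}
Let $V$ be a $(K,\delta)$-tame profile of class $(\ell,\delta)$. Let $u$ be a field with $V[u]=V+O(\tau^{-\gamma})$ and $P(u)=O(\tau^{-2-\nu})$, where $\nu\ge\gamma$. Then there is a field $u_+$ with
\[
\pa(u_+-u)=O(\tau^{-1-\nu}),\qquad V[u_+]=V+O(\tau^{-\gamma}),\qquad P(u_+)=O(\tau^{-2-\nu-\gamma}).
\]
\end{lemma}

\begin{proof}
\emph{Correction away from the light cone.} Let $w=-\Box^{-1}P(u)$ and $u'=u+w$. By \eqref{eq:boxinv}, $\pa w=O(\tau^{-1-\nu})$. So $u'$ is a field and $V[u']=V+O(\tau^{-\gamma})$. Since $P(u)+\Box w=0$, Lemma~\ref{lem:comp}(d) gives
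\[
P(u')=O(\tau^{-2-\nu}\jq^{-\gamma})+O(\tau^{-2-2\nu})=O(\tau^{-2-\nu}\jq^{-\gamma}).
\]

\emph{Correction in the wave zone.} Put $f=\chi r^2P(u')$. Then $f=O(\tau^{-\nu}\jq^{-\gamma})$. Since $\jq\sim\tau$ where $\chi\ne1$, we also have
\[
P(u')=r^{-2}f+O(\tau^{-2-\nu-\gamma}).
\]
By Lemma~\ref{lem:transport} there is a solution $Y=O(\tau^{-\nu}\jq^{-\gamma})$ of $\A'[V]Y=-f$. Let $w'=\I[Y]$ and $u_+=u'+w'$. By Lemma~\ref{lem:basic}(c), $w'=O(\tau^{-\nu-\gamma})$, $\pa w'=O(\tau^{-1-\nu})$ and $Y[w']=Y+O(\tau^{-\nu-\gamma})$. Together with $V[u']=V+O(\tau^{-\gamma})$ this gives
\[
\A'[V[u']]\,Y[w']=\A'[V]Y+O(\tau^{-\nu-\gamma})=-f+O(\tau^{-\nu-\gamma}).
\]
The left side and $f$ are supported in $\W$. So Lemma~\ref{lem:comp}(c), with $\mu=\nu+\gamma$, shows that $P'[u']w'=-r^{-2}f+O(\tau^{-2-\nu-\gamma})$. By Lemma~\ref{lem:comp}(d),
\[
P(u_+)=P(u')+P'[u']w'+O(\tau^{-2-2\nu})=O(\tau^{-2-\nu-\gamma}).\qedhere
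\]
\end{proof}

\begin{prop}\label{prop:asym}
Let $M$ be fixed before $\ell$ and $\delta$, and let $V$ be a $(K,\delta)$-tame solution of \eqref{eq:asym} of class $(\ell,\delta)$. Then there is a field $u_{asym}$ with
\[
V[u_{asym}]=V+O(\tau^{-\gamma}),\qquad P(u_{asym})=O(\tau^{-M}).
\]
\end{prop}

\begin{proof}
Let $u_0=u_N+\I[V-V_N]$. By Lemma~\ref{lem:basic}(c), $u_0$ is a field with $V[u_0]=V+O(\tau^{-\gamma})$. Hence $\A(V[u_0])=O(\tau^{-\gamma})$, and $P(u_0)=O(\tau^{-2-\gamma})$ by Lemma~\ref{lem:comp}(b). Now apply Lemma~\ref{lem:step} $\lceil M/\gamma\rceil$ times.
\end{proof}

\subsection{Two solutions with the same profile.}

\begin{prop}\label{prop:agree}
Let $M$ be fixed before $\ell$ and $\delta$. Let $u$ and $u'$ be solutions of \eqref{eq:sys} of class $(\ell,\delta)$ that radiate the same $(K,\delta)$-tame profile $V$. Then $\pa(u'-u)=O(\tau^{-M})$.
\end{prop}

\begin{proof}
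Put $\sigma=\gamma/4$. By \eqref{eq:interp}, $V[u]$ and $V[u']$ are both $V+O(\tau^{-\sigma})$, and the tails agree. So Lemma~\ref{lem:transport} applies to $\A'[V[u]]$. Let $w=u'-u$ and $Y=Y[w]=V[u']-V[u]$. By Lemma~\ref{lem:basic}(a) and \eqref{eq:d1}, $\pa w=O(\tau^{-1-\sigma})$. It suffices to show that, for $\nu\ge\sigma$,
\begin{equation}\label{eq:improve}
\pa w=O(\tau^{-1-\nu})\quad\Longrightarrow\quad\pa w=O(\tau^{-1-\nu-\sigma}).
\end{equation}

Since $P(u+w)=P(u)$, Lemma~\ref{lem:comp}(d) gives
\begin{equation}\label{eq:diff}
P'[u]w=O(\tau^{-2-\nu-\sigma}),\qquad\Box w=O(\tau^{-2-\nu}\jq^{-\sigma}).
\end{equation}
The function $\psi=w-\Box^{-1}\Box w$ is a free wave, and $\pa\psi=O(\tau^{-1-\nu})$ by \eqref{eq:boxinv}. Kirchhoff's formula, with data at a late time $t'$, shows that $|\pa\psi(t,x)|\les(t')^{-\nu+c\delta}$. Letting $t'\to\infty$, we see that $\psi$ is constant, and we subtract this constant from $w$. Then \eqref{eq:boxinv} gives $w=O(\tau^{-\nu-\sigma})$.

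We also have $Y=O(\tau^{-\nu})$. So Lemma~\ref{lem:comp}(c), with $\mu=\nu+\sigma$, and \eqref{eq:diff} give $\A'[V[u]]Y=O(\tau^{-\nu-\sigma})$. By the uniqueness in Lemma~\ref{lem:transport}, $Y$ is the solution constructed there, and hence $Y=O(\tau^{-\nu-\sigma})$. Now \eqref{eq:d1} gives \eqref{eq:improve}.
\end{proof}

\section{Estimate of the remainder}\label{sec:rem}

It remains to pass from a rapidly decaying error to an exact solution. Only (T1) is used in this section.

\subsection{A backward energy estimate with polynomial loss.}

Let $\varrho=(t^2+r^2)^{1/2}$, which is comparable to $\tau$. For $j\ge5$ and $m\ge0$ we set
\[
\|w\|(t)=\sum_{|I|\le j}t^{-|I|}\,\|\varrho^mD\,\pa\pa^Iw(t)\|_{L^2},
\]
where $\pa^I$ is a product of spacetime translations.

\begin{lemma}\label{lem:energy}
There is a number $\Lambda$, depending only on the system and on $\gamma$, $K$, $j$, $m$, with the following property. Let $u$ be a field such that $V[u]$ satisfies \textup{(T1)} with constant $K+1$. Then there are $C$ and $T$ such that, if $T\le t_1\le t_2$ and $w$ satisfies on $[t_1,t_2]\times\R^3$
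\begin{equation}\label{eq:boot}
P(u+w)-P(u)=f,\qquad|\pa\pa^Iw|\le\tau^{-2}\quad(|I|\le j-2),
\end{equation}
then
\[
\|w\|(t_1)\le C\Big(\frac{t_2}{t_1}\Big)^{\Lambda}\|w\|(t_2)+C\int_{t_1}^{t_2}\Big(\frac t{t_1}\Big)^{\Lambda}\sum_{|I|\le j}\|\varrho^m\pa^If(t)\|_{L^2}\,\ud t .
\]
Here $w$ is assumed to be of class $C^{j+2}$, with $\|w\|$ bounded on $[t_1,t_2]$.
\end{lemma}

The point is that $\Lambda$ does not depend on the constants in \eqref{eq:class}, nor on $\ell$ and $\delta$.

\begin{proof}
We write $C_*$ for constants that depend only on the system and on $\gamma,K,j,m$, and $o(1)$ for quantities that tend to zero as $t\to\infty$ independently of $w$. Put $\bar\pa_\alpha=\pa_\alpha+\ho_\alpha\pa_t$, $\psi_I=\pa^Iw$, and
\[
|\pa\psi|_*^2=\sum_{|I|\le j}t^{-2|I|}|D\pa\psi_I|^2,\qquad|\bar\pa\psi|_*^2=\sum_{|I|\le j}t^{-2|I|}|D\bar\pa\psi_I|^2 .
\]
Let $\tilde h=h(\pa u+\pa w)$ and $g=\operatorname{diag}(-1,1,1,1)+\tilde h$. By \eqref{eq:boot}, $\tilde h-h$ and its first derivatives are bounded by $C\tau^{-2}$.

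\emph{The differentiated equations.} We claim that
\begin{equation}\label{eq:pointwise}
t^{-|I|}\,|D\,g^{\alpha\beta}\pa_\alpha\pa_\beta\psi_I|\le\frac{C_*+o(1)}t|\pa\psi|_*+C\tau^{-1+c\delta}\jq^{-\gamma}|\bar\pa\psi|_*+|\pa^If| .
\end{equation}
When $\pa^I$ is applied to the equation, three kinds of terms appear besides $g^{\alpha\beta}\pa_\alpha\pa_\beta\psi_I$ and $\pa^If$.

The linear terms of top order are $B^\alpha\pa_\alpha\psi_I$ and $\pa_\lambda h^{\alpha\beta}\,\pa_\alpha\pa_\beta\psi_J$ with $|J|=|I|-1$. Outside $\W$ their coefficients are $O(\tau^{-1-\gamma})$. In $\W$ we substitute $\pa_\alpha=-\ho_\alpha\pa_t+\bar\pa_\alpha$. The terms that contain $\bar\pa$ are bounded by the second term in \eqref{eq:pointwise}. By \eqref{eq:good} and Lemma~\ref{lem:comp}(a), the remaining terms have coefficients $r^{-1}\M[V[u]]$ and $r^{-1}\ho_\lambda G(\pa_qV[u])$, up to $O(\tau^{-1-\gamma})$. They are bounded by the first term in \eqref{eq:pointwise}, because of (T1).

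The other linear terms are bounded by $C\tau^{-1+c\delta}|\pa\psi_J|$ with $|J|<|I|$. The weight $t^{-|I|}$ gains a factor $t^{-1}$, so they contribute $o(1)t^{-1}|\pa\psi|_*$.

In each nonlinear term, all factors $\pa\psi_J$ have $|J|\le|I|$, and all but one have $|J|\le(j+1)/2\le j-2$. By \eqref{eq:boot} they also contribute $o(1)t^{-1}|\pa\psi|_*$. This proves \eqref{eq:pointwise}.

\emph{The energy identity.} For a scalar function $\psi$ let
\[
\mathcal J^\alpha=-g^{\alpha\beta}\pa_\beta\psi\,\pa_t\psi+\tfrac12\delta^\alpha_0\,g^{\beta\lambda}\pa_\beta\psi\,\pa_\lambda\psi .
\]
For large $t$ we have $\frac14|\pa\psi|^2\le\mathcal J^0\le|\pa\psi|^2$, and
\[
\pa_\alpha\mathcal J^\alpha=-\pa_t\psi\,g^{\alpha\beta}\pa_\alpha\pa_\beta\psi-R,\qquad R=\pa_\alpha\tilde h^{\alpha\beta}\,\pa_\beta\psi\,\pa_t\psi-\tfrac12\pa_t\tilde h^{\alpha\beta}\,\pa_\alpha\psi\,\pa_\beta\psi .
\]
The same substitution as before gives
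\[
|R|\le\frac{C_*+o(1)}t|\pa\psi|^2+C\tau^{-1+c\delta}\jq^{-1}|\bar\pa\psi||\pa\psi|,
\]
and
\[
\big|\ho_\alpha\mathcal J^\alpha+\tfrac12|\bar\pa\psi|^2\big|\le\tfrac12|\ho_\alpha\ho_\beta\tilde h^{\alpha\beta}|\,|\pa\psi|^2+C\tau^{-1+c\delta}|\bar\pa\psi||\pa\psi| .
\]
Let $c_0=(1+\sup|G(V[u])|)^{-1}$, and let $a(q)$ be the bounded function with $a(0)=0$ and $a'=-c_0\jq^{-1-\gamma}$. By Lemma~\ref{lem:comp}(a),
\[
|a'|\,|\ho_\alpha\ho_\beta\tilde h^{\alpha\beta}|\le(2+o(1))/t .
\]
Summing over the components $\psi_I^i$, we define
\[
\mathcal E(t)=\sum_{I,i}\int e^{a(q)}\varrho^{2m}\,t^{-2|I|-2\kappa_i}\,\mathcal J^0[\psi^i_I]\,\ud x .
\]
Then $\mathcal E^{1/2}$ is comparable to $\|w\|$. The logarithmic derivatives of the power weights are at most $C_*/t$, and $\pa_\alpha e^a=a'\ho_\alpha e^a$. Hence
\begin{multline*}
\frac{\ud\mathcal E}{\ud t}\ge\int e^a\varrho^{2m}\Big(\frac{c_0}2\jq^{-1-\gamma}|\bar\pa\psi|_*^2-\frac{C_*+o(1)}t|\pa\psi|_*^2\\
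-C\tau^{-1+c\delta}\jq^{-\gamma}|\bar\pa\psi|_*|\pa\psi|_*-\sum_{|I|\le j}|\pa^If|\,|\pa\psi|_*\Big)\ud x .
\end{multline*}
Since $t\tau^{-2}\jq^{-2\gamma}\le\tau^{-\gamma}\jq^{-1-\gamma}$, the third term is bounded in absolute value by
\[
t^{-1}|\pa\psi|_*^2+C\tau^{-\gamma+2c\delta}\jq^{-1-\gamma}|\bar\pa\psi|_*^2 .
\]
For large $t$ the last expression is absorbed by the first two terms. Thus
\[
\frac{\ud\mathcal E}{\ud t}\ge-\frac{2\Lambda}t\,\mathcal E-C\mathcal E^{1/2}\sum_{|I|\le j}\|\varrho^m\pa^If\|_{L^2}
\]
with $\Lambda=C_*$. Integrating backwards proves the lemma.
\end{proof}

\subsection{Existence.}

\begin{prop}\label{prop:exact}
Given $K$, $k$ and $m_0\ge0$, there is an $M$ with the following property. Let $u_{asym}$ be a field such that $V[u_{asym}]$ satisfies \textup{(T1)} with constant $K+1$, and $P(u_{asym})=O(\tau^{-M})$. Then there is a solution $u=u_{asym}+u_{rem}$ of \eqref{eq:sys} on a half-space $t\ge T$ with $\pa u_{rem}=O_{k,0}(\tau^{-m_0})$.
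\end{prop}

\begin{proof}
Take $j=k+5$, $m=m_0+k+2$, and $M=\Lambda+j+m+5$, with $\Lambda$ from Lemma~\ref{lem:energy}. For large $R$ let $f_R=-\chi(\varrho/R)P(u_{asym})$, and solve
\[
P(u_{asym}+w)-P(u_{asym})=f_R,\qquad w=0\quad\text{for }t\ge R,
\]
backwards in time. By the local existence theorem for quasilinear wave equations \cite[Section 6.4]{H97}, the solution exists and keeps its Sobolev regularity as long as $\pa w$ stays small and $\pa^2w$ stays bounded. It has compact support in $x$.

We have $\|\varrho^m\pa^If_R\|_{L^2}\les t^{m-M+2}$, uniformly in $R$. As long as the bound in \eqref{eq:boot} holds, Lemma~\ref{lem:energy} gives $\|w\|(t)\les t^{m-M+3}$. Hence $\|\varrho^m\pa\pa^Iw\|_{L^2}\les t^{j+m-M+4}\le t^{-1}$ for $|I|\le j$. By Sobolev's inequality,
\begin{equation}\label{eq:final}
|\pa\pa^Iw|\le Ct^{-1}\tau^{-m}\qquad(|I|\le j-2),
\end{equation}
with $C$ independent of $R$. Since $m\ge2$, this improves the bound in \eqref{eq:boot} for $t\ge T$, with $T$ independent of $R$. So $w$ exists for $t\ge T$ and satisfies \eqref{eq:final} there.

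Subtract the constant $w(T,0)$ and let $R\to\infty$. By the Arzel\`a--Ascoli theorem a subsequence converges in $C^{k+3}_{loc}$ to a function $u_{rem}$, and $P(u_{asym}+u_{rem})=0$. The coefficients of $Z$ are $O(\tau)$, so \eqref{eq:final} gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Take $M$ from Proposition~\ref{prop:exact} with $m_0=2$ and $\max(k,2)$ derivatives. Take $u_{asym}$ from Proposition~\ref{prop:asym}. It satisfies (T1) with constant $K+1$ by Lemma~\ref{lem:rough}, so we obtain a solution $u$. This solution is of class $(k,\eps)$, and $V[u]-V=O_{\max(k,2),c\delta}(\tau^{-\gamma})$. It is $(K+1,2\delta)$-tame by Lemma~\ref{lem:rough}. Formula \eqref{eq:precise} follows from \eqref{eq:d1} for $u_{asym}-u_N$.
\end{proof}

\subsection{Uniqueness.}

\begin{proof}[Proof of the first statement of Theorem~\ref{thm:main}(iii)]
Let $u$ and $u'$ radiate $V$. By \eqref{eq:interp} and Lemma~\ref{lem:rough}, $V[u]$ satisfies (T1) with constant $K+1$. Take $\Lambda$ from Lemma~\ref{lem:energy} with $j=5$ and $m=0$, and let $M=\Lambda+4$. By Proposition~\ref{prop:agree}, $w=u'-u$ satisfies \eqref{eq:boot} with $f=0$ for large $t$, and $\|w\|(t)\les t^{2-M}$. Letting $t_2\to\infty$ in Lemma~\ref{lem:energy} gives $\pa w=0$.
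\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bij}]
Let $V$ be a tame regular solution of \eqref{eq:asym}, with constant $K$. For each $k\ge\ell_0$ and $\eps\le\delta_0$, part (i) gives a solution of class $(k,\eps)$ that radiates $V$. By (iii) any two of these agree for large $t$, up to a constant. So they define a single solution, which is regular and tame with constant $K+1$. In the same way, (ii) and (iii) show that a tame regular solution of \eqref{eq:sys} radiates a tame regular solution of \eqref{eq:asym}. By (iii) the two maps are inverse to each other.
\end{proof}

\section{Solutions of arbitrary amplitude}\label{sec:large}

In this section we prove Theorems~\ref{thm:scalar} and~\ref{thm:non} and work out the examples. We use the following observation. If $G(V)$ is bounded, $\kappa_i\le\delta/2$, and
\begin{equation}\label{eq:easy}
|G(\pa_qV)|+|D\M[V]D^{-1}|\le\delta\qquad\text{for large }s,
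\end{equation}
then $V$ is $(1,\delta)$-tame, by Gronwall's inequality.

\subsection{Scalar equations and triangular systems.}

\begin{lemma}\label{lem:scalar}
Let $n=1$, and let $V$ be a profile of class $(2,\delta)$ with $|\A(V)|+|\pa_q\A(V)|\les t^{-\gamma/2}$. Then $V$ is bounded, and $Q'(V)$ and $G(\pa_qV)$ tend to zero uniformly as $s\to\infty$. In particular $V$ is $(1,\delta')$-tame for every $\delta'>0$.
\end{lemma}

\begin{proof}
Write $Q(V)=Q_0(\omega)V^2$ and $G(V)=G_0(\omega)V$. Both $V$ and $\pa_qV$ are bounded on bounded intervals of $s$, so all characteristics exist for $s\ge s_0$. Along them, $y_1=Q_0V/2$ and $y_2=-G_0\pa_qV/2$ satisfy
\[
\dot V=y_1V+e_0,\qquad\dot y_1=y_1^2+e_1,\qquad\dot y_2=y_2^2+2y_1y_2+e_2,\qquad|e_i|\le Ce^{-\gamma s/2}.
\]
The function $\tilde y=y_1-2C\gamma^{-1}e^{-\gamma s/2}$ satisfies $\dot{\tilde y}\ge y_1^2$. If it were ever positive, it would blow up. So $y_1\le2C\gamma^{-1}e^{-\gamma s/2}$, and the first equation shows that $V$ is bounded.

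Let $\epsilon>0$. There is an $s_\epsilon$ such that $\dot y_1\ge y_1^2/2$ whenever $s\ge s_\epsilon$ and $|y_1|\ge\epsilon$. Since $y_1$ does not blow up, $y_1<\epsilon$ for $s\ge s_\epsilon$. The same inequality gives $y_1\ge-\epsilon$ for $s\ge s_\epsilon+2/\epsilon$. Thus $y_1\to0$ uniformly. The same argument now applies to $y_2$. Since $\M[V]=4y_1+2y_2$, \eqref{eq:easy} holds with $D=1$ and any $\delta'>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scalar}]
If $u$ is a regular solution, then $V[u]$ is a regular profile, and $\A(V[u])=O(\tau^{-\gamma})$ by Lemma~\ref{lem:comp}(b). So for $n=1$ the theorem follows from Lemma~\ref{lem:scalar} and Corollary~\ref{cor:bij}.

In the triangular case $\M[V]=Q'(V)$ is strictly lower triangular. For any regular profile, its entries are bounded by a multiple of $t^{\delta/4n}$. With $\kappa_i=i\delta/2n$ we get $D\M[V]D^{-1}\to0$, so \eqref{eq:easy} holds.
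\end{proof}

\subsection{Profiles generated by symbols.}

\begin{lemma}\label{lem:forward}
Let $V$ be a smooth solution of \eqref{eq:asym} for $s\ge0$ such that $V|_{s=0}$ is a symbol. Suppose that $G(V)$ and $A=|Q'(V)|+|G|\,|\pa_qV|$ are bounded, and let $a=\limsup_{s\to\infty}\sup_{q,\omega}A$. Then $V$ is of class $(\ell,\delta)$ for every $\delta>C_\ell\,a$, where $C_\ell$ depends only on the system and on $\ell$.
\end{lemma}

\begin{proof}
Put $\bar V=V-V_N$ and $V_{i,J}=\pa_q^i\Omega^J\bar V$. We have
\[
(2\pa_s+G(V)\pa_q)\bar V=\tfrac12Q'(V)\bar V-G(V)\pa_qV_N .
\]
Differentiating, and ordering the terms by $i+2|J|$ as in \eqref{eq:comm}, we get
\[
(2\pa_s+G(V)\pa_q)V_{i,J}=\M_{i,J}V_{i,J}+R_{i,J},\qquad|\M_{i,J}|\le C_iA .
\]
For $i+2|J|\le1$, the term $R_{i,J}$ is bounded and supported in $|q|\le1$. Otherwise it is a quadratic expression in derivatives of $V_N$ and in the $V_{i',J'}$ with $i'+2|J'|<i+2|J|$. Each of its terms either has two factors coming from $\bar V$ and $i$ derivatives $\pa_q$ in total, or has $i+1$ derivatives $\pa_q$.

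Along a characteristic, $\jq$ changes by at most a factor $C(1+s)$ on $[0,s]$. By induction and Gronwall's inequality,
\[
|V_{i,J}|\les e^{(C_{i,J}a+\epsilon)s}\jq^{-\gamma-i}\qquad\text{for every }\epsilon>0.
\]
The derivatives in $s$ are estimated from the equation.
\end{proof}

\subsection{Examples.}\label{sec:examples}

\subsubsection{John's equation.}

For $\Box u=(\pa_tu)^2$ we have $E=\{0\}$ and $2\pa_sV=V^2$. A solution that exists for all large $s$ satisfies $V\le0$. Conversely, a symbol $V_0\le0$ generates the bounded solution $V=V_0/(1-sV_0/2)$, with $|V|\le2/s$. It is regular by Lemma~\ref{lem:forward}, and Theorem~\ref{thm:scalar} applies.

\subsubsection{Irrotational compressible Euler flow.}

Let $\nabla\phi$ be the velocity of a polytropic gas with adiabatic exponent $\Gamma_0>1$, and normalise the sound speed of the constant state to $1$. Then
\[
-\pa_t^2\phi-2\pa_i\phi\,\pa_i\pa_t\phi-\pa_i\phi\,\pa_j\phi\,\pa_i\pa_j\phi+\Big(1-(\Gamma_0-1)\big(\pa_t\phi+\tfrac12|\nabla\phi|^2\big)\Big)\triangle\phi=0 .
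\]
Here $F=0$, so every $N$ is a tail. The asymptotic equation is
\[
2\pa_sV+(\Gamma_0+1)V\pa_qV=0 .
\]
A profile that solves it for all large $s$ satisfies $\pa_qV\ge0$. Conversely, a symbol with $\pa_qV_0\ge0$ generates a smooth bounded solution, with $\pa_qV$ bounded and $0\le(\Gamma_0+1)\pa_qV\le2/s$. It is regular by Lemma~\ref{lem:forward}, and Theorem~\ref{thm:scalar} applies.

Since $V$ increases from $0$ to $N(\omega)$, the tail vanishes only if $V=0$. With Lemma~\ref{lem:scalar} and Theorem~\ref{thm:main}(ii), (iii) for $K=1$, this gives a rigidity statement. There are $\ell$ and $\delta>0$ such that every solution with $\|\pa Z^I\phi(t)\|_{L^2}\les t^\delta$ for $|I|\le\ell$ is constant.

\subsubsection{The symmetric top.}

In the cases above, the matrix $D\M D^{-1}$ tends to zero. An example in which it stays large is the system, for real $u^1$ and complex $v$,
\[
\Box u^1=0,\qquad\Box v=i\,\pa_tu^1\,\pa_tv .
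\]
The asymptotic system for the profiles $V^1$ and $U$ of $u^1$ and $v$ is $\pa_sV^1=0$, $2\pa_sU=iV^1U$. The eigenvalues of $\M$ are $0$ and $\pm iV^1$. Every symbol generates a regular solution, which rotates for ever.

For a regular profile with $\A(V)=O(\tau^{-\gamma})$, both $V^1$ and $|U|$ are bounded. The propagator of $\M$ then grows at most linearly in $|s'-s|$. So all regular solutions of either system are tame, and Corollary~\ref{cor:bij} is again a bijection between all regular solutions.

\subsubsection{Chaotic radiation.}

Let $X$ be a vector field on $\R^d$ whose components are polynomials of degree at most two, and let $x(s)$, $s\ge0$, be a bounded orbit. For $V=(V^0,V')\in\R^{1+d}$ define the quadratic map
\[
Q(V)=\big(0,\;2(V^0)^2X(V'/V^0)\big),
\]
and consider $\Box u=Q(\pa_tu)$. For $0\le\zeta\in C_c^\infty(\R\times\Sp)$, the profile $V^0=\zeta$, $V'=\zeta\,x(\zeta s)$ solves \eqref{eq:asym}. If $\sup\zeta$ is small, Theorem~\ref{thm:small}(i) gives a solution that radiates it. On each light ray with $\zeta>0$, the last $d$ components of $r\pa_ru/\zeta$ approach the orbit $x(\zeta\ln t)$.

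\subsection{Non-uniqueness.}

\begin{proof}[Proof of Theorem~\ref{thm:non}]
Here $G=0$ and $Q(V)=(0,V^1V^2)$. Choose $V^1=V^1(q)\in C_c^\infty(\R)$ with $-2a\le V^1\le0$ and $V^1=-2a$ on $[-1,1]$. Then $V=(V^1,0)$ solves \eqref{eq:asym} and satisfies (T1). For large $t$ the function $u^1=r^{-1}\int_{-\infty}^qV^1\,\ud q'$ is a smooth free wave. So $u_*=(u^1,0)$ solves the system, and $V[u_*]=V+O(\tau^{-1})$.

The function $Y=(0,t^{-a}Y_0)$ solves $\A'[V]Y=0$. Let $u_0=u_*+\I[Y]$. The system is linear in $u^2$, so Lemma~\ref{lem:basic}(c) and Lemma~\ref{lem:comp}(c) give
\[
P(u_0)=P'[u_*]\,\I[Y]=O(\tau^{-2-a-\gamma}).
\]
We now repeat the proof of Lemma~\ref{lem:step}, starting with $\nu=a+\gamma$. All errors and corrections have vanishing first component. Tameness was used only to solve the transport equation, which here reads $2\pa_sY^2-V^1Y^2=f$. It is solved by
\[
Y^2(s)=-\frac12\int_s^\infty e^{(s-s')V^1/2}f(s')\,\ud s' .
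\]
The exponential is at most $e^{a(s'-s)}$, and it equals $1$ for large $|q|$. So the estimate of Lemma~\ref{lem:transport} holds for $\nu\ge a+\gamma$.

After finitely many steps, Proposition~\ref{prop:exact} applies with $m_0=a+2$. It gives a solution $u$ of class $(k,\eps)$ with first component $u^1$ and with $|\pa(u-u_0)|\les\tau^{-1-a-\gamma/2}$. This solution has the stated properties.
\end{proof}

\section{Solutions of small amplitude}\label{sec:small}

We now prove Theorem~\ref{thm:small}. Let $(\ell_1,\delta_1)$ be the pair given by Theorem~\ref{thm:main} for $K=1$ and $(k,\eps)=(\ell_0,\delta_0)$. In both parts, the smallness gives \eqref{eq:easy} with $D=1$ and $\delta=\delta_1$, for $V$ and for $V[u]$ respectively. So it suffices to show that $V$ and $u$ are of class $(\ell_1,\delta_1)$. For $V$ this is Lemma~\ref{lem:forward}, since $a\le C\eta$. For $u$ it follows from the next proposition and the Klainerman--Sobolev inequality \cite{K85}
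\begin{equation}\label{eq:KS}
|f(t,x)|\les\tau^{-1}\jq^{-1/2}\sum_{|I|\le2}\|Z^If(t)\|_{L^2}.
\end{equation}
Two solutions in (ii) that agree for large $t$ agree for all $t\ge0$, by uniqueness for the Cauchy problem.

\begin{prop}
Let $\ell\ge11$ and $\delta>0$. There are $\eta,\eta_0>0$ such that every solution as in Theorem~\ref{thm:small}(ii) satisfies $\|\pa Z^Iu(t)\|_{L^2}\les(1+t)^\delta$ for $|I|\le\ell$.
\end{prop}

\begin{proof}
We choose $\kappa$ small in terms of $\ell$ and $\delta$, then $\eta\ll\kappa$, and then $\eta_0\ll\eta$. The constants $C$ and $c$ below depend only on the system and on $\ell$.

If $h\not\equiv0$, let $o(I)$ be the number of translations in $Z^I$ plus twice the number of other fields. If $h\equiv0$, let $o(I)=2|I|$. Put $e(I)=\max(o(I)-1,0)$ and $A_I=|\pa Z^Iu|$. Let $g=\operatorname{diag}(-1,1,1,1)+h(\pa u)$.

\emph{The commuted equations.} As long as the $A_J$ with $|J|\le(\ell+1)/2$ are bounded, we have
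\begin{equation}\label{eq:commuted}
|g^{\alpha\beta}\pa_\alpha\pa_\beta Z^Iu|\le C\sum A_JA_{J'}+\text{(products of three or more factors }A_J).
\end{equation}
In every product, each index has length at most $|I|$, and the lengths add up to at most $|I|+1$. In the quadratic terms $o(J)+o(J')\le o(I)+1$, with equality only if $o(J),o(J')\ge1$. Indeed, the extra unit is the second derivative in $h\,\pa^2u$. If no field falls on $h$, then the term on the right of \eqref{eq:commuted} comes from a commutator, which lowers $o$ by two. It follows that
\begin{equation}\label{eq:orders}
e(J)+e(J')\le e(I),\qquad e(J)+o(J')\le o(I).
\end{equation}

We prove by continuity that
\begin{equation}\label{eq:B}
A_I\le\eta(1+t)^{-1+\kappa e(I)}\qquad(|I|\le\ell-5).
\end{equation}
For $e(I)=0$ this is the hypothesis. For the other $I$ it holds near $t=0$, by \eqref{eq:KS}. Assume that it holds on an interval $[0,t_*]$.

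\emph{The energy.} Let
\[
\mathcal E(t)=\sum_{|I|\le\ell}(1+t)^{-\kappa o(I)}\|\pa Z^Iu(t)\|_{L^2}.
\]
In each product in \eqref{eq:commuted}, all factors but one have length at most $(\ell+1)/2\le\ell-5$. By \eqref{eq:orders} and \eqref{eq:B}, the $L^2$ norm of \eqref{eq:commuted} is at most $C\eta(1+t)^{-1+\kappa o(I)}\mathcal E$. Also $|\pa g|\le C\eta(1+t)^{-1}$. The standard energy inequality gives
\begin{equation}\label{eq:E}
\mathcal E(t)\le C\eta_0(1+t)^{C\eta}.
\end{equation}
By \eqref{eq:KS} and the proof of Lemma~\ref{lem:basic}(a), after a constant is subtracted from $u$,
\begin{equation}\label{eq:weak}
\tau\jq^{1/2}A_I+\tau^{1/2}|Z^Iu|\le C\eta_0(1+t)^{c\kappa}\qquad(|I|\le\ell-2).
\end{equation}
This improves \eqref{eq:B} where $t\le4$ or $|q|\ge t/4$.

\emph{The wave zone.} In the remaining region, let $|I|\le\ell-5$ and $e(I)\ge1$. Put $Y_I=r\pa_rZ^Iu$ and $b=r\ho_\alpha\ho_\beta h^{\alpha\beta}$, so that $|b|\le C\eta$. The errors in \eqref{eq:d2} and \eqref{eq:d3} involve at most two more fields $Z$. So \eqref{eq:commuted}--\eqref{eq:B} and \eqref{eq:weak} give
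\[
|(2\pa_s+b\,\pa_q)Y_I|\le C\eta^2e^{\kappa e(I)s}+C\eta_0e^{-s/4}.
\]
Followed backwards, each characteristic reaches $t=4$ or $|q|=t/4$. There $|Y_I|\le C\eta_0$ by \eqref{eq:weak}. Hence
\[
|Y_I|\le C\eta_0+C\eta^2\kappa^{-1}t^{\kappa e(I)}.
\]
By \eqref{eq:good} and \eqref{eq:weak}, $tA_I\le C|Y_I|+C\eta_0$. This improves \eqref{eq:B} by a factor of two for all $I$ with $e(I)\ge1$.

So \eqref{eq:B} and \eqref{eq:E} hold for all $t\ge0$. The proposition follows once $2\ell\kappa+C\eta\le\delta$.
\end{proof}

\appendix

\section{Appendix for the flat wave equation}

\subsection{The radial estimate.}

The following is the radial estimate of \cite[Appendix A.3]{LS23}, for the weights that we need.

\begin{lemma}\label{lem:radial}
Let $\nu>0$, $0\le\beta\le1$ and $j\ge2$. Suppose that $|Z^If|\le\tau^{-2-\nu}\jq^{-\beta}$ for $|I|\le j$ and $t\ge T\ge2$. Then
\[
w(t,x)=\Box^{-1}f(t,x)=-\frac1{4\pi}\int_{\R^3}f(t+|y|,x+y)\,\frac{\ud y}{|y|}
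\]
solves $\Box w=f$, and
\[
|Z^Iw|\les\tau^{-\nu-\beta}\ln\tau\quad(|I|\le j),\qquad|Z^I\pa w|\les\tau^{-1-\nu}\ln\tau\quad(|I|\le j-1).
\]
\end{lemma}

\begin{proof}
The bound for $f$ is a function $\bar f(t,r)$ of $t$ and $r$ only. Computing the spherical means, and changing variables to $\xi=t'+\rho$ and $\zeta=t'-\rho$, we get
\[
|w(t,x)|\le\frac1{2r}\int_t^\infty\!\!\int_{|r-t'+t|}^{r+t'-t}\rho\,\bar f(t',\rho)\,\ud\rho\,\ud t'\les\int_{t+r}^\infty\xi^{-1-\nu}\,\ud\xi\cdot\frac1r\int_{t-r}^{t+r}\langle\zeta\rangle^{-\beta}\,\ud\zeta .
\]
The last factor is bounded by a multiple of $\tau^{-\beta}\ln\tau$, as one sees by considering $r\le t/2$ and $r\ge t/2$ separately.

The operator $\Box^{-1}$ commutes with translations, rotations and boosts. For the scaling field $S$ we have $S\Box^{-1}=\Box^{-1}(S+2)$. These identities are clear for $f$ of compact support, and follow in general by cutting off at $\varrho\sim R$ and letting $R\to\infty$. This gives the bound for $Z^Iw$. Finally $\pa w=\Box^{-1}\pa f$, and by \eqref{eq:gain} the function $\pa f$ satisfies the hypothesis with $\beta=1$ and $j-1$ derivatives.
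\end{proof}

\subsection{The free wave with a homogeneous tail.}

\begin{lemma}\label{lem:tail}
For every $\ell$, the free wave \eqref{eq:tail} satisfies
\[
\pa_\alpha u_N=r^{-1}\ho_\alpha V_N+O_{\ell,0}(\jq\tau^{-2}),\qquad\pa_\alpha\pa_\beta u_N=r^{-1}\ho_\alpha\ho_\beta\,\pa_qV_N+O_{\ell,0}(\tau^{-2}).
\]
In particular $\pa u_N=O_{\ell,0}(\tau^{-1})$.
\end{lemma}

\begin{proof}
Let $A_\alpha(\omega,z)$ be the mean of $\hat\sigma_\alpha N(\sigma)$ over the circle $\sigma\cdot\omega=z$. Such means of a smooth function are smooth on $\Sp\times[-1,1]$; see \cite[Appendix A.2]{LS23}. We have $A_\alpha(\omega,1)=\ho_\alpha N(\omega)$, so
\[
A_\alpha(\omega,z)=\ho_\alpha N(\omega)+(z-1)\widetilde A_\alpha(\omega,z)
\]
with $\widetilde A_\alpha$ smooth. For $t\ge2$ the substitution $\rho=rz-t$ gives
\[
r\pa_\alpha u_N=r\int_{-1}^1A_\alpha(\omega,z)\,\theta'(rz-t)\,\ud z=\ho_\alpha V_N+\int_{-\infty}^q\frac{\rho-q}r\,\widetilde A_\alpha\Big(\omega,\frac{t+\rho}r\Big)\theta'(\rho)\,\ud\rho .
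\]
All terms vanish for $q\le-1$, and $\theta'$ is supported in $[-1,1]$. For $q\ge-1$ we have $r\sim\tau$, the $Z$-derivatives of $\omega$ and $t/r$ are bounded, and $|Z^Iq|\les\jq$. So the last integral is $O_{\ell,0}(\jq\tau^{-1})$. This is the first formula. The second follows by differentiating it and using \eqref{eq:gain}.
\end{proof}

Evaluating the first formula at $q=t^{1/2}$ shows that a field determines its tail. At fixed $t$, the function $-r\pa_tu_N$ tends as $r\to\infty$ to the mean of $N$ over the great circle orthogonal to $\omega$. This is the Funk transform that appears in \cite{LS23}.

\end{document}
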